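\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\numberwithin{equation}{section}

\title[Stability of Hartree ground states]{Distorted vector fields and asymptotic stability of ground states for the Hartree equation with Coulomb interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Hartree equation
\[ i\partial_t u=-\tfrac12\Delta u+Vu+(|x|^{-1}*|u|^2)u, \]
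where $V$ may have a Coulomb singularity and a Coulomb tail. We prove that a ground state whose total field is repulsive at infinity is asymptotically stable, provided its linearization has no nonzero eigenvalue. No symmetry is assumed. Both the radiation and the soliton acquire logarithmic phase corrections, which we determine. For Schwartz potentials with one bound state and a regular threshold, we verify the spectral condition for all small ground states. For these potentials we also show that every small solution in the energy space converges locally to the orbit of a ground state or to zero. The proofs of the last two results build on the idea of Donninger and Krieger to define vector fields on the distorted Fourier side.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent A stable solitary wave is expected to attract nearby solutions, the excess being radiated to infinity. For Schr\"odinger equations with short-range nonlinearities there is an extensive theory of this phenomenon. It does not cover the Coulomb interaction, which is the one that governs the mean-field dynamics of charged particles. Our subject is the problem
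\begin{equation}\label{eq:main}
\left\{\begin{array}{l}
i\partial_t u=-\tfrac12\Delta u+Vu+\Phi[|u|^2]u,\quad t>1,\ x\in\R^3,\\
u(1,\cdot)=u_1,
\end{array}\right.
\end{equation}
where $\Phi[\rho]:=|x|^{-1}*\rho$. Starting at $t=1$ merely simplifies the formulas. The external potential is real and belongs to the following class.

\begin{hypothesis}\label{hyp:V}
There are constants $c_0,c_\infty\in\R$ such that
\begin{itemize}
\item $V-c_0|x|^{-1}\in C^\infty(\R^3)$,
\item $|\partial^\alpha(V-c_\infty|x|^{-1})|\leq C_\alpha|x|^{-2-|\alpha|}$ for $|x|\geq1$ and all $\alpha$.
\end{itemize}
\end{hypothesis}

This includes Schwartz potentials and the atomic potential $V=-Z_0/|x|$. Eq.~\eqref{eq:main} is globally well-posed in $H^1$ and in $\Sigma:=\{f\in H^1: xf\in L^2\}$, and it conserves mass and energy \cite{ChaGla,Caz}.

A \emph{ground state} with frequency $\omega>0$ is a positive function $Q\in H^2$ with
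\[ L_-Q=0,\qquad L_-:=-\tfrac12\Delta+V+\Phi[Q^2]+\omega. \]
It gives rise to the solution $e^{i\omega t}Q$. Two long-range effects complicate the dynamics nearby. First, the potential in $L_-$ has the tail $Z/|x|$, where
\[ Z:=c_\infty+\|Q\|_{L^2}^2. \]
This tail is present even if $V$ has compact support. Second, the radiation generates a field of size $1/t$, which is not integrable in time.

\subsection{Main results}

Set $Bf:=Q\Phi[Qf]$. The linearization of Eq.~\eqref{eq:main} at $e^{i\omega t}Q$ is
\[ i\partial_tv=\mc Lv,\qquad \mc Lv:=L_-v+2B\Re v. \]
On pairs $(v,\bar v)$ the real-linear operator $\mc L$ is represented by
\[ \mc H:=\sigma_3\begin{pmatrix}L_-+B&B\\B&L_-+B\end{pmatrix},\qquad \sigma_3:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}, \]
which acts on $L^2(\R^3,\C^2)$ with domain $H^2$.

\begin{hypothesis}\label{hyp:Q}
The ground state $Q$, whose frequency we call $\omega_0$, has the following properties.
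\begin{itemize}
\item The tail is repulsive, i.e., $Z>0$.
\item The operator $\mc H$ has no eigenvalue other than $0$.
\end{itemize}
\end{hypothesis}

We assume nothing about the size of $Q$ or about resonances of $\mc H$. By Lemma \ref{lem:branch}, $Q$ lies on a smooth branch $\omega\mapsto Q_\omega$ of ground states.

\begin{theorem}[Asymptotic stability]\label{thm:stab}
Assume Hypotheses \ref{hyp:V} and \ref{hyp:Q} and fix $0<a\leq\frac1{200}$. If $\eps:=\|u_1-Q\|_\Sigma$ is sufficiently small, then the solution of Eq.~\eqref{eq:main} has the form
\[ u(t)=e^{i\theta(t)}\big(Q_{\omega(t)}+\eta(t)\big) \]
with real $C^1$ functions $\theta,\omega$, and there is an $\omega_+=\omega_0+O(\eps)$ such that
\begin{align*}
|\omega(t)-\omega_+|+\int_t^\infty\|\jx^{-4}\eta(s)\|_{H^1}^2\,ds&\leq C\eps^2t^{-2+2a},\\
\|(x+it\nabla)\eta(t)\|_{L^2}&\leq C\eps t^a,\\
\|\eta(t)\|_{L^q}&\leq C_q\,\eps t^{-3(\frac12-\frac1q)}
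\end{align*}
for all $t\geq1$ and $2\leq q<\frac6{1+4a}$.
\end{theorem}

The last bound is the decay rate of free waves. The asymptotic behavior, however, is not free.

\begin{theorem}[Modified scattering]\label{thm:scat}
In the situation of Theorem \ref{thm:stab} there exist $w_+\in L^2\cap L^4$ and $\theta_+\in\R$ such that
\begin{align*}
u(t,x)={}&e^{i(\omega_+t-\nu_+\log t+\theta_+)}Q_{\omega_+}(x)\\
&+t^{-\frac32}e^{i\frac{|x|^2}{2t}-i\Lambda(\frac xt)\log t}\,w_+(\tfrac xt)+O_{L^2}(\eps t^{-\frac1{20}}),
\end{align*}
where, with $Z_+:=c_\infty+\|Q_{\omega_+}\|_{L^2}^2$,
\[ \Lambda(y):=\frac{Z_+}{|y|}+\Phi[|w_+|^2](y),\qquad \nu_+:=\int_{\R^3}\frac{|w_+(y)|^2}{|y|}\,dy. \]
\end{theorem}

In particular, the phase of the soliton drifts logarithmically whenever $w_+\neq0$. Next, we turn to the classical setting of small solitary waves, where Hypothesis \ref{hyp:Q} can be proved.

\begin{hypothesis}\label{hyp:S}
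We have $V\in\mc S(\R^3)$, the operator $H_V:=-\frac12\Delta+V$ has exactly one negative eigenvalue, and $0$ is neither an eigenvalue nor a resonance of $H_V$.
\end{hypothesis}

Let $\varphi>0$ be the normalized eigenfunction. A family of standing waves $Q[z]=z\varphi+O(|z|^3)$, with $z\in\C$ small, bifurcates from zero; see Section \ref{sec:smallproofs}. For $z>0$ they are ground states.

\begin{theorem}[Small ground states]\label{thm:small}
Assume Hypothesis \ref{hyp:S}. For all sufficiently small $z>0$, the ground state $Q[z]$ satisfies Hypothesis \ref{hyp:Q}. Thus, Theorems \ref{thm:stab} and \ref{thm:scat} apply to it.
\end{theorem}

Our last result requires no localization of the data.

\begin{theorem}[Small solutions in the energy space]\label{thm:energy}
Assume Hypothesis \ref{hyp:S}. If $\eps:=\|u_1\|_{H^1}$ is sufficiently small, then $u(t)=Q[z(t)]+\eta(t)$, where $|z(t)|$ converges as $t\to\infty$ and
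\[ \int_1^\infty\|\jx^{-2}\eta(t)\|_{H^1}^2\,dt\leq C\eps^2,\qquad \lim_{t\to\infty}\|\jx^{-2}\eta(t)\|_{L^2}=0. \]
\end{theorem}

\subsection{Related work}

Asymptotic stability of small solitary waves goes back to Soffer and Weinstein \cite{SofWei} and Pillet and Wayne \cite{PilWay}. Large ones were treated under spectral assumptions by Buslaev and Perelman \cite{BusPer} and Cuccagna \cite{Cuc}. The closest result on solitary waves is due to Gustafson, Nakanishi, and Tsai \cite{GNT}. It covers small data in the energy space and Hartree kernels in $L^1+L^{3/2,\infty}$, so the slowest admissible power is $|x|^{-2}$. Fr\"ohlich, Tsai, and Yau \cite{FTY} construct wave operators for a Hartree soliton plus radiation, and the stability question for Hartree solitons is raised in \cite[Section 4.4]{FroLen}. For atoms, Lenzmann and Lewin \cite{LenLew} prove time-averaged bounds on the trapped mass and conjecture that all weak limit points of a solution are stationary. They single out modified scattering as an obstacle to a full description.

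In the absence of a soliton, much more is known about the Coulomb interaction. For $V=0$, small solutions exhibit modified scattering \cite{HayNau,KatPus,PauXie}. For $V=\kappa/|x|$ with $\kappa>0$, radial dispersive estimates are proved in \cite{BTVZ} and modified wave operators are constructed in \cite{Hua}. Xie \cite{Xie} recently obtained modified scattering for this potential, and for a class of other nonnegative ones, for all data in $\Sigma$. That result has no rate and rests on the bound $\|(x+it\nabla)u\|_{L^2}\lesssim t^{1/2}$. It is noted in \cite{Xie} that the quantitative small data argument given there does not extend to the nonradial Coulomb problem. Here we reduce $t^{1/2}$ to $t^a$, and we do so in the presence of a soliton. To the best of our knowledge, Theorems \ref{thm:stab}--\ref{thm:small} are the first asymptotic stability results with modified scattering for a solitary wave of Eq.~\eqref{eq:main}.

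Section \ref{sec:small} draws on the paper of Donninger and Krieger \cite{DonKri} on linear wave equations in one dimension. They define the scaling vector field on the distorted Fourier side, where it commutes with the flow, and estimate its difference from the physical one. This difference is related to the transference operator of \cite{KST}. Comparisons of this kind have since been used for cubic Schr\"odinger equations on the line \cite{Ste,KSW} and for vortices \cite{LPPSS}.

\subsection{Method of proof}

Let $H=-\frac12\Delta+W$ and let $A$ be the generator of dilations. Then $i[H,A]=2H-U$ with $U=2W+x\cdot\nabla W$. In time-dependent terms, the idea of \cite{DonKri} is to replace $A$ by
\[ A+E,\qquad E=-\int_0^\infty e^{isH}Ue^{-isH}\,ds, \]
on the continuous subspace. Formally, $i[H,A+E]=2H$, and $A+E$ generates dilations of the distorted frequency $\xi$. On that side, $E$ has a kernel of the form $F(\xi,\xi')/(|\xi|^2-|\xi'|^2+i0)$. We use this idea in Section \ref{sec:small}.

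For Theorem \ref{thm:stab}, $W$ is a smooth potential with tail $Z/|x|$. The operator $t-\frac12H^{-1}(A+E)$ formally commutes with the flow, so it trades a factor $t$ for a weight in space. Division by $|\xi|^2$ is harmless because the repulsive tail expels low frequencies from compact sets. On the other hand, $U\sim Z/|x|$ and the integral defining $E$ diverges logarithmically. We work with $A$ itself, treat $U$ by a Duhamel integral over a finite interval, and show that its divergent part comes with an arbitrarily small constant (Lemma \ref{lem:scaling}). This needs a bound on $(x+it\nabla)\eta$. We obtain it from a pseudoconformal energy, in the spirit of \cite{GinVel}, in which the potential energy is cut off at $|x|\simeq t^{2/3}$. The resulting errors are controlled by the conserved weight $|\xi|^{-2}$ (Lemmas \ref{lem:weight} and \ref{lem:conf}). The two estimates close because of the small constant.

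For Theorems \ref{thm:small} and \ref{thm:energy} we take $H=H_V$. Now $E$ is bounded and, as in \cite{DonKri}, the absence of a resonance yields a gain at small frequencies. This allows us to localize $E$ and add it to a Morawetz multiplier, where it cancels the trapping potential. The Coulomb interaction then enters with a favorable sign. The combination of a virial inequality on a large scale with a second, local estimate is modeled on \cite{KMM,CucMae}.

\subsection{Further discussion}

For $V=-Z_0/|x|$, the condition $Z>0$ describes negative ions. Such ground states exist \cite{Lieb}, but we do not verify the eigenvalue condition for them. Under Hypothesis \ref{hyp:S}, and for ground states of any size, that condition only concerns eigenvalues in the essential spectrum; see Remark \ref{rem:gap}. Internal modes and the case $Z\leq0$ are not treated. The admissible size of $\eps$ in Theorem \ref{thm:stab} depends on $Q$ and $a$, and we have not optimized the exponent $\frac1{20}$.

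\subsection{Notations and conventions}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^3)$, the latter being linear in the first slot. We set $\jx:=(1+|x|^2)^{1/2}$, and $H^{k,\sigma}$ is the space with norm $\|f\|_{k,\sigma}:=\|\jx^\sigma f\|_{H^k}$. Mixed norms such as $L^2H^{k,\sigma}$ are taken over $[1,T]$ unless stated otherwise, and constants never depend on $T$.

Fix a smooth, radial, nonincreasing cut-off $\chi$ that equals $1$ for $|x|\leq1$ and vanishes for $|x|\geq2$, and set $\chi_R(x):=\chi(x/R)$. Let $p:=-i\nabla$. For a real gradient field $b$ we put $A_b:=\frac12(b\cdot p+p\cdot b)$, so that $A=A_x$. For a real potential $Y$ we have
\begin{equation}\label{eq:comm}
i[-\tfrac12\Delta+Y,A_b]=p\cdot(\nabla b)p-\tfrac14\Delta\nabla\cdot b-b\cdot\nabla Y.
\end{equation}

\section{Spectral theory for a repulsive Coulomb tail}

In this section we split $\mc L$ into a repulsive Schr\"odinger operator $H$ and a localized remainder, and we derive the stationary estimates for $H$.

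\subsection{The branch of ground states}

Set $L_+:=L_-+2B$.

\begin{lemma}\label{lem:branch}
Every ground state lies on a branch $\omega\mapsto Q_\omega$ of ground states which is smooth with values in $H^{2,\sigma}$ for all $\sigma$. The derivative $Q':=\partial_\omega Q_\omega$ satisfies $L_+Q'=-Q$ and $\langle Q,Q'\rangle<0$. All eigenvalues of $\mc H$ are real, and $0$ has algebraic multiplicity two.
\end{lemma}

\begin{proof}
The operators $L_\pm$ have essential spectrum $[\omega,\infty)$, and $Q$ decays exponentially. Since $Q>0$, we have $L_-\geq0$ and $\ker L_-=\C Q$. The Coulomb kernel is positive definite, so $L_+$ is positive and invertible. It remains invertible after conjugation with $e^{\mu\jx}$ for small $\mu>0$. The implicit function theorem in $e^{-\mu\jx}H^2$ yields the branch and $Q'=-L_+^{-1}Q$. By continuity, $0$ remains the lowest eigenvalue of $L_-$, so $Q_\omega>0$.

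Note that $\sigma_3\mc H\geq0$. If $\mc Hf=\lambda f$ with $\lambda\notin\R$, then $\langle\sigma_3\mc Hf,f\rangle=\lambda\langle\sigma_3f,f\rangle$ must vanish. Hence $\mc Hf=0$ and $f=0$. In the variables $(f_1+f_2,f_1-f_2)$, the operator $\mc H$ becomes $\left(\begin{smallmatrix}0&L_-\\L_+&0\end{smallmatrix}\right)$. Its kernel is spanned by $(0,Q)$, which is the image of $(-Q',0)$. The chain stops there because $\langle Q,Q'\rangle\neq0$.
\end{proof}

Until Section \ref{sec:small} we assume Hypotheses \ref{hyp:V} and \ref{hyp:Q}. We restrict $\omega$ to a small neighborhood of $\omega_0$, in which all constants are uniform, and we usually drop the subscript $\omega$.

By elliptic regularity, all derivatives of $Q$ decay exponentially. Thus $V+\Phi[Q^2]-Z/|x|$ is a symbol of order $-2$ for $|x|\geq1$. Choose $R_0$ so large that, for $|x|\geq R_0$, the function $V+\Phi[Q^2]$ takes values in $(0,1]$ and decreases along rays. Define
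\[ W:=\chi_{R_0}+(1-\chi_{R_0})(V+\Phi[Q^2]),\qquad H:=-\tfrac12\Delta+W. \]
Then $|\partial^\alpha W|\leq C_\alpha\jx^{-1-|\alpha|}$ and
\begin{equation}\label{eq:W}
W\simeq\jx^{-1},\qquad x\cdot\nabla W\leq0,\qquad |W+x\cdot\nabla W|\lesssim\jx^{-2}.
\end{equation}
Let $V_1:=c_0\chi_{r}/|x|$, with $r\leq\frac12$ so small that $|V_1|\leq\frac1{16}|x|^{-2}$. We obtain
\begin{equation}\label{eq:split}
\mc L=H+\omega+\mc V,\qquad \mc V=V_1+\mc V_2,\qquad \mc V_2v=V_2v+2B\Re v,
\end{equation}
where $V_2$ is real, Lipschitz, and compactly supported. For every $\sigma$, the decay of $Q$ and the inequalities of Sobolev and Hardy give
\begin{equation}\label{eq:loc}
\begin{aligned}
\|\Phi[Qf]\|_{L^\infty}+\|\jx^2\nabla\Phi[Qf]\|_{L^\infty}&\lesssim\|f\|_{1,-\sigma},\\
\|\mc Vf\|_{0,\sigma}+\|\mc V_2f\|_{1,\sigma}&\lesssim\|f\|_{1,-\sigma}.
\end{aligned}
\end{equation}
The component of $v$ in the generalized kernel is measured by
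\[ \Pi v:=\big(\langle\Re v,Q\rangle,\langle\Im v,Q'\rangle\big)\in\R^2. \]

\subsection{The inverse of $H$}

Although $0$ belongs to the spectrum of $H$, inverting $H$ costs only one power of $x$. This regularity at the threshold is a known feature of slowly decaying positive potentials \cite{Yaf,Nak}.

\begin{lemma}\label{lem:inv}
For $\sigma\in\R$ and $k\in\{-1,0\}$, the operator $H^{-1}$ extends to a bounded map $H^{k,\sigma}\to H^{k+2,\sigma-1}$. Moreover,
\begin{equation}\label{eq:inv}
\|H^{-1}f\|_{0,-1}+\|\nabla H^{-1}f\|_{0,-\frac12}+\|\nabla^2H^{-1}f\|\lesssim\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $f\in\mc S$, $\mu>0$, and $g=(H+\mu)^{-1}f\in\mc S$. Pairing the equation with $\jx^{2\tau}g$ gives
\[ \int\big(W-\tfrac12\tau^2\jx^{-2}\big)\jx^{2\tau}|g|^2\leq\|f\|_{0,\tau+\frac12}\|g\|_{0,\tau-\frac12}. \]
The case $\tau=0$ shows $\|g\|_{0,-1/2}\lesssim\|f\|_{0,1/2}$. For $\tau>0$, the negative term is dominated by $\frac12W$ outside a compact set, and on that set we use the case $\tau=0$. Thus $\|g\|_{0,\sigma-1}\lesssim\|f\|_{0,\sigma}$ for $\sigma\geq\frac12$, uniformly in $\mu$. Duality gives the same for $\sigma\leq\frac12$.

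Now let $\mu\to0$. Since $\Delta g=2(Wg-f)$, we obtain the claim for $k=0$ and the bound on $\nabla^2g$ in Eq.~\eqref{eq:inv}. The bound on $\nabla g$ follows by an integration by parts. Duality yields the case $k=-2$, and interpolation the case $k=-1$.
\end{proof}

\subsection{Resolvent bounds and smoothing}

For $R>0$ and $s=|x|/R$ we set
\[ b_R:=\frac x{1+s},\qquad \|g\|_{(R)}^2:=\int\left[\frac{|\nabla g|^2}{(1+s)^2}+\frac{|g|^2}{R^2(1+s)^4}\right]dx. \]
We have $\nabla b_R\geq(1+s)^{-2}$ and $-\Delta\nabla\cdot b_R=\frac{8+2s}{R^2s(1+s)^4}$. Hence Eq.~\eqref{eq:comm} gives the Morawetz inequality
\begin{equation}\label{eq:Mor}
\langle i[-\tfrac12\Delta+Y,A_{b_R}]g,g\rangle\geq\tfrac12\|g\|_{(R)}^2-\int b_R\cdot\nabla Y\,|g|^2.
\end{equation}
We apply it to $\mc R(\lambda):=(H-\lambda)^{-1}$, following the multiplier method of \cite{PerVeg}.

\begin{lemma}\label{lem:res}
For $\lambda\in\C\setminus[0,\infty)$ and $g=\mc R(\lambda)f$ we have
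\[ \|g\|_{1,-2}+|\lambda|^\frac12\|g\|_{0,-2}+\sup_{0<R\leq1}R^{-\frac32}\|g\|_{L^2(|x|\leq R)}\lesssim\|f\|_{0,2}. \]
\end{lemma}

\begin{proof}
Let $\mu$ be the sum of the first two terms. Pairing the equation with $g$ gives $|\Im\lambda|\|g\|^2\leq|\langle f,g\rangle|$ and $\frac12\|\nabla g\|^2\leq|\lambda|\|g\|^2+|\langle f,g\rangle|$. Therefore,
\[ |\Im\lambda|\|g\|\|\nabla g\|\leq2|\lambda|^\frac12|\langle f,g\rangle|\leq2\mu\|f\|_{0,2}. \]
For $Y=W$, the left-hand side of Eq.~\eqref{eq:Mor} equals $2\Im\langle\lambda g+f,A_{b_R}g\rangle$. Since $|A_{b_R}g|\lesssim R(|\nabla g|+|g|/|x|)$ and $x\cdot\nabla W\leq0$, Hardy's inequality yields $R^{-1}\|g\|_{(R)}^2\lesssim\mu\|f\|_{0,2}$. This bounds the squares of the first and third terms. Pairing the equation with $\jx^{-4}g$ gives $|\lambda|\|g\|_{0,-2}^2\lesssim\|g\|_{1,-2}^2+\mu\|f\|_{0,2}$. Hence $\mu\lesssim\|f\|_{0,2}$, and the claim follows.
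\end{proof}

\begin{lemma}\label{lem:Kato}
If $i\partial_tv=(H+\omega)v+N+F$, then for $k=\pm1$,
\[ \|v\|_{L^2H^{k,-2}}\lesssim\|v(1)\|_{H^k}+\|N\|_{L^1H^k}+\|F\|_{L^2H^{k-1,2}}. \]
For $k=1$ the right-hand side also bounds $\|v\|_{L^\infty L^2}$.
\end{lemma}

\begin{proof}
By Kato's theorem \cite{Kat}, the uniform bound on $\jx^{-2}\mc R(\lambda)\jx^{-2}$ implies $\|e^{-itH}f\|_{L^2(\R,H^{0,-2})}\lesssim\|f\|$. The isomorphism $H+1:H^{k+2,\sigma}\to H^{k,\sigma}$ commutes with the flow. Together with interpolation, this extends the estimate to $|k|\leq2$ and takes care of $v(1)$ and $N$. The contribution of $F$ is bounded by Lemma \ref{lem:res} and Plancherel's theorem in $t$ if $k=1$, and we pass to $k=-1$ by means of $H+1$. For the last claim, differentiate $\|v\|^2$.
\end{proof}

\section{Vector field bounds}

The aim of this section is a weighted estimate for the linearized flow, Proposition \ref{prop:lin}. All statements remain valid if $V_1$, $\mc V_2$, and $\Pi$ are replaced by zero.

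\subsection{The weight $|\xi|^{-2}$ in physical space}

For $t\geq1$ we define $J:=x-tp$, $\ell:=t^{2/3}$, and
\[ m:=\min\{t\jx^{-\frac12},t^2\jx^{-2}\},\qquad n:=\frac{t^2}{\ell^2+|x|^2}. \]
Since $t^2=\ell^3$, we have $n\leq\ell$ and $m^2\simeq t^2\chi_\ell W+n^2$. Our basic norm is
\[ \|f\|_{X_t}^2:=\|f\|_{H^1}^2+\|Jf\|^2+\|mf\|^2. \]
For fixed $t$ it is equivalent to the norm of $\Sigma$. We have $|Jf|=t|\nabla(e^{-i|x|^2/(2t)}f)|$ and $t|\nabla f|\leq|Jf|+|xf|$. Thus, by the inequalities of Hardy and Sobolev,
\begin{gather}
t\|f\|_{1,-1}+t\|f\|_{L^6}\lesssim\|f\|_{X_t}\lesssim t\|f\|_{1,1},\label{eq:Hardy}\\
\|\phi f\|_{X_t}\lesssim\big(\|\phi\|_{L^\infty}+\|\nabla\phi\|_{L^3}\big)\|f\|_{X_t}.\label{eq:mult}
\end{gather}
The next lemma compares $n$ with $H^{-1}$, which is multiplication by $2|\xi|^{-2}$ on the distorted Fourier side.

\begin{lemma}\label{lem:weight}
Uniformly in $t\geq1$ we have
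\[ \|H^{-1}f\|\lesssim\|f\|_{X_t},\qquad \|nf\|\lesssim\|f\|_{X_t}^\frac34\|H^{-1}f\|^\frac14. \]
\end{lemma}

\begin{proof}
We may assume $f\in\mc S$. For the first bound we estimate $\langle f,h\rangle$, where $h=H^{-1}\phi$, $\phi\in\mc S$, and $\|\phi\|=1$. By Eq.~\eqref{eq:inv}, $|\langle\chi_\ell f,h\rangle|\lesssim\ell\|\chi_\ell f\|\lesssim\|nf\|$. Set $\beta:=(1-\chi_\ell)x/|x|^2$ and $h_1:=\beta\cdot ph$. Using $x=J+tp$ twice, we find
\begin{align*}
\langle(1-\chi_\ell)f,h\rangle={}&\langle Jf,\beta h\rangle+t\langle f,-i(\nabla\cdot\beta)h\rangle\\
&+t\big\langle Jf,\tfrac x{|x|^2}h_1\big\rangle+t^2\big\langle f,p\cdot\big(\tfrac x{|x|^2}h_1\big)\big\rangle.
\end{align*}
All integrands are supported in $|x|\geq\ell$, where $t|x|^{-2}\leq|x|^{-1/2}$ and $t^2|x|^{-2}\simeq n$. By Eq.~\eqref{eq:inv} and Hardy's inequality, the first three terms are $O(\|Jf\|)$ and the last one is $O(\|nf\|)$.

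For the second bound, let $g=H^{-1}f$ and $e_j(h)^2:=\int n^j(|\nabla h|^2+W|h|^2)$. Since $|\nabla n|\lesssim nW^{1/2}$,
\[ \|nf\|^2=\langle n^2f,Hg\rangle\lesssim e_3(f)e_1(g). \]
We have $n^{3/2}\leq t$ and $n^{1/2}|x|\leq t$, so $n^{3/2}|\nabla f|\leq|Jf|+n|f|$. Also $n^3W\lesssim m^2$. Thus $e_3(f)\lesssim\|f\|_{X_t}$. Finally, we pair $Hg=f$ with $ng$ and use $|\Delta n|\lesssim1$ and the first bound. This gives
\[ e_1(g)^2\lesssim\|nf\|\|g\|+\|g\|^2\lesssim\|f\|_{X_t}\|g\|. \qedhere \]
\end{proof}

\subsection{A modified conformal energy}

We now construct an energy which is equivalent to $\|\cdot\|_{X_t}^2$ and, up to local terms, grows by an arbitrarily small power of $t$.

\begin{lemma}\label{lem:conf}
For every $\delta>0$ there are Hermitian forms $\mc K_t$, $t\geq1$, with $\mc K_t(f)\simeq_\delta\|f\|_{X_t}^2$ and the following property. If $v\in C([1,T],\Sigma)$ solves
\[ i\partial_tv=(H+\omega+V_1)v+N+F \]
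with $N\in L^1\Sigma$ and $F\in L^2H^{1,6}$, then, in the integrated sense,
\[ \frac d{dt}\mc K_t(v)\leq\frac\delta t\mc K_t(v)+C_\delta\Big(\|N\|_{X_t}\|v\|_{X_t}+t^2\|v\|_{1,-4}^2+t^2\|F\|_{1,6}^2\Big). \]
\end{lemma}

\begin{proof}
We carry out the computation for Schwartz data and sources, with $|x|^{-1}$ in $V_1$ replaced by $(|x|^2+\mu^2)^{-1/2}$. The constants are independent of $\mu$, and the approximate solutions converge in $C([1,T],\Sigma)$. So this suffices.

Let $\vartheta>0$ be small. Choose a nonnegative $\psi\in C_c^\infty([0,\infty))$ with $\psi=3$ on $[0,2]$ and $(s\psi(s))'\geq-\vartheta$, and set $b:=\psi(|x|/\ell)x$. Then $\nabla b\geq-\vartheta$. On the support of $b$ we have $n\simeq_\vartheta\ell$ and
\[ |x|+|b|+t|\partial_tb|\lesssim_\vartheta n,\qquad t^2|\Delta\nabla\cdot b|\lesssim_\vartheta n^2. \]
In particular,
\begin{equation}\label{eq:Ab}
t|\langle A_bv,v\rangle|+t|\langle A_{t\partial_tb}v,v\rangle|\lesssim_\vartheta\|nv\|\|v\|_{X_t}.
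\end{equation}
With $Y:=\chi_\ell W+V_1$ and a large constant $M$ we define
\begin{gather*}
K:=|J|^2+2t^2Y-tA_b,\\
\mc K_t(v):=\langle Kv,v\rangle+\langle(H+V_1+1)v,v\rangle+M\|H^{-1}v\|^2.
\end{gather*}
For any constant $C_\vartheta$, Lemma \ref{lem:weight} and Young's inequality give
\begin{equation}\label{eq:absorb}
C_\vartheta\|nv\|\|v\|_{X_t}\leq\vartheta\|v\|_{X_t}^2+C_\vartheta'\|H^{-1}v\|^2.
\end{equation}
By Hardy's inequality, $\int|V_1||v|^2\leq\frac14\min\{\|\nabla v\|^2,t^{-2}\|Jv\|^2\}$. Combining this with Eqs.~\eqref{eq:Ab} and \eqref{eq:absorb}, we obtain, for small $\vartheta$ and $M\geq M(\vartheta)$,
\begin{equation}\label{eq:coerc}
c\|v\|_{X_t}^2+\tfrac M2\|H^{-1}v\|^2\leq\mc K_t(v)\lesssim_{\vartheta,M}\|v\|_{X_t}^2.
\end{equation}
Here $c>0$ is independent of $\vartheta$ and $M$.

Let $\mathbf D:=\partial_t+i[H+V_1,\cdot\,]$. We have $\mathbf DJ=t\nabla(W+V_1)$ and $\mathbf DY=\partial_tY+\Re(\nabla Y\cdot p)$, where $\Re$ denotes the symmetric part. Using $tp=x-J$ and Eq.~\eqref{eq:comm}, we find
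\begin{align*}
\mathbf DK={}&2t\Re\big(\nabla[(1-\chi_\ell)W]\cdot J\big)+2t(2+t\partial_t+x\cdot\nabla)Y\\
&-A_{b+t\partial_tb}-t\,p\cdot(\nabla b)p+\tfrac t4\Delta\nabla\cdot b+t\,b\cdot\nabla(W+V_1).
\end{align*}
Note that $t^2|\nabla[(1-\chi_\ell)W]|\lesssim n$ and $(t\partial_t+x\cdot\nabla)\chi_\ell=\frac13x\cdot\nabla\chi_\ell\leq0$. Moreover, $b\cdot\nabla W\leq3\chi_\ell\,x\cdot\nabla W$ by Eq.~\eqref{eq:W}, and $b=3x$ on the support of $V_1$. It follows that
\begin{align*}
\langle\mathbf DK\,v,v\rangle\leq{}&\frac{2\vartheta}t\|Jv\|^2+\frac{C_\vartheta}t\|nv\|\|v\|_{X_t}\\
&+t\int\big[\chi_\ell(4W+5x\cdot\nabla W)+4V_1+5x\cdot\nabla V_1\big]|v|^2.
\end{align*}
By Eq.~\eqref{eq:W}, $4W+5x\cdot\nabla W=-W+O(\jx^{-2})$ is negative outside a fixed ball. Hence the last term is at most $Ct\|v\|_{1,-4}^2$. By Eqs.~\eqref{eq:absorb} and \eqref{eq:coerc}, the sum of the first two terms is at most $\frac\delta t\mc K_t(v)$ if $3\vartheta\leq c\delta$ and $M\geq2C_\vartheta'/\delta$.

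The second term in $\mc K_t$ is conserved by the homogeneous flow. In the derivative of the third, $V_1$ contributes $2M\Im\langle H^{-2}V_1v,v\rangle=O(\|v\|_{1,-4}^2)$ by Lemma \ref{lem:inv}. Finally, the sources contribute $2\Im\mc K_t(N+F,v)$. Cauchy--Schwarz gives $|\mc K_t(N,v)|\lesssim\|N\|_{X_t}\|v\|_{X_t}$. The definition of $\mc K_t$ and Lemma \ref{lem:inv} give $|\mc K_t(F,v)|\lesssim t^2\|F\|_{1,6}\|v\|_{1,-4}$.
\end{proof}

\subsection{The scaling vector field}

The local term in Lemma \ref{lem:conf} calls for local decay with an extra factor $t$. The following lemma shows that, locally in space, multiplication by $t$ almost commutes with the solution operator.

\begin{lemma}\label{lem:scaling}
Let $v\in C([1,T],\Sigma)$ and $v^\sharp\in C([1,T],L^2)$ solve
\[ i\partial_tv=(H+\omega)v+N+G,\qquad i\partial_tv^\sharp=(H+\omega)v^\sharp+tG,\qquad v^\sharp(1)=0. \]
Then, for all $R\geq1$ and with $C$ independent of $R$,
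\begin{align*}
\|tv-v^\sharp\|_{L^2H^{1,-4}}\leq{}&C\int_1^T\big(R^{-\frac12}\|v\|_{X_t}+R^\frac12\|v\|\big)\frac{dt}t\\
&+C_R\Big(\|v(1)\|_\Sigma+\int_1^T\|N\|_{X_t}\,dt+\|G\|_{L^2H^{0,4}}\Big).
\end{align*}
\end{lemma}

\begin{proof}
Let $S:=A-2tH$ and $U:=2W+x\cdot\nabla W$. Then $\partial_tS+i[H,S]=-U$. Since $S=p\cdot J+\frac{3i}2-2tW$, Eq.~\eqref{eq:Hardy} gives $\|Sf\|_{H^{-1}}\lesssim\|f\|_{X_t}$. The function
\[ \zeta:=Sv+2Hv^\sharp=Av-2H(tv-v^\sharp)\in C([1,T],H^{-2}) \]
has initial value $Sv(1)$ and solves
\[ i\partial_t\zeta=(H+\omega)\zeta-iUv+SN+AG. \]
The Duhamel integral of $Uv$ plays the role of the operator $E$. We split $U$ at $|x|=R$. The inner part satisfies $\|1_{|x|\leq R}Uv\|_{0,2}\leq C_R\|v\|_{1,-2}$. For the outer part, note that at each point $t\jx^{-1}$ equals either $\jx^{-1/2}m$ or $m^{1/2}$. Hence $t\jx^{-1}\leq R^{-1/2}m+R^{1/2}$ for $|x|\geq R$, and
\[ t\|1_{|x|>R}Uv\|\lesssim R^{-\frac12}\|v\|_{X_t}+R^\frac12\|v\|. \]
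We apply Lemma \ref{lem:Kato} to $v$ with $k=1$. We then apply it to $\zeta$ with $k=-1$, placing $SN$ and the outer part in $L^1H^{-1}$, and $AG$ and the inner part in $L^2H^{-2,2}$. This bounds $\|v\|_{L^2H^{1,-2}}+\|\zeta\|_{L^2H^{-1,-2}}$ by the right-hand side of the claim. To conclude, we use Lemma \ref{lem:inv}:
\[ \|tv-v^\sharp\|_{1,-4}\lesssim\|Av-\zeta\|_{-1,-3}\lesssim\|v\|_{1,-2}+\|\zeta\|_{-1,-2}. \qedhere \]
\end{proof}

\subsection{The linear estimate}

We say that $\mc L$ has \emph{local energy decay} if all solutions $v\in C([1,T],L^2)$ of $i\partial_tv=\mc Lv+F$ with $v(1)=0$ satisfy
\begin{equation}\label{eq:LED}
\|v\|_{L^2H^{1,-4}}\lesssim\|F\|_{L^2H^{0,4}}+\|\Pi v\|_{L^2(1,T)}.
\end{equation}
This property is established in the next section. Here we upgrade it to a bound in the norm
\[ \|\eta\|_{\mc X_T}:=\sup_{1\leq t\leq T}t^{-a}\Big(\|\eta(t)\|_{X_t}+\|s\eta(s)\|_{L^2_s(1,t;H^{1,-4})}\Big). \]

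\begin{proposition}\label{prop:lin}
Let $0<a<\frac14$ and suppose that $\mc L$ has local energy decay. If $\eta\in C([1,T],\Sigma)$ solves $i\partial_t\eta=\mc L\eta+N+F$, then $\|\eta\|_{\mc X_T}\leq C_a\mc D$, where
\[ \mc D:=\|\eta(1)\|_\Sigma+\sup_{1\leq t\leq T}t^{-a}\int_1^t\|N\|_{X_s}\,ds+\|tF\|_{L^2H^{1,6}}+\|t\,\Pi\eta\|_{L^2(1,T)}. \]
\end{proposition}

\begin{proof}
Given $f$ and $\tilde F$, let $f^\sharp$ solve $i\partial_tf^\sharp=(H+\omega)f^\sharp+\mc Vf+\tilde F$ with $f^\sharp(1)=0$. Then $i\partial_tf^\sharp=\mc Lf^\sharp+\mc V(f-f^\sharp)+\tilde F$. On every interval $[1,t]$, Eqs.~\eqref{eq:LED} and \eqref{eq:loc} therefore imply
\begin{equation}\label{eq:compare}
\|f\|_{L^2H^{1,-4}}\lesssim\|f-f^\sharp\|_{L^2H^{1,-4}}+\|\tilde F\|_{L^2H^{0,4}}+\|\Pi f\|_{L^2}.
\end{equation}

First take $(f,\tilde F)=(\eta,F)$. Then $f-f^\sharp$ solves the equation of Lemma \ref{lem:Kato} with data $\eta(1)$ and source $N$. Hence $\|\eta\|_{L^2(1,t;H^{1,-4})}\lesssim\mc Dt^a$. With $G:=\mc V\eta+F$, another application of Lemma \ref{lem:Kato} gives
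\[ \|G\|_{L^2(1,t;H^{0,4})}+\|\eta(t)\|\lesssim\mc Dt^a. \]
Next take $(f,\tilde F)=(s\eta,sF)$. Then $f-f^\sharp$ is estimated by Lemma \ref{lem:scaling}, and Eq.~\eqref{eq:compare} yields
\[ \|s\eta\|_{L^2(1,t;H^{1,-4})}\lesssim\mc D_Rt^a,\qquad \mc D_R:=R^{-\frac12}\|\eta\|_{\mc X_T}+C_R\mc D. \]
Finally, we use Lemma \ref{lem:conf} with $\delta=a$ and localized source $\mc V_2\eta+F$. Summing over dyadic time intervals, we obtain
\begin{align*}
t^{-a}\mc K_t(\eta)&\lesssim\mc D^2+\int_1^ts^{-a}\big(\|N\|_{X_s}\|\eta\|_{X_s}+s^2\|\eta\|_{1,-4}^2\big)ds\\
&\lesssim t^a\big(\mc D^2+\mc D\|\eta\|_{\mc X_T}+\mc D_R^2\big).
\end{align*}
Thus $\|\eta\|_{\mc X_T}^2\lesssim\mc D\|\eta\|_{\mc X_T}+R^{-1}\|\eta\|_{\mc X_T}^2+C_R\mc D^2$. The implicit constant depends on $a$ but not on $R$, so it remains to choose $R$ large.
\end{proof}

\section{Local energy decay}

In this section we derive Eq.~\eqref{eq:LED} from the absence of nonzero eigenvalues.

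\subsection{Continuity of the resolvent}

The strength of the tail of $W$ varies with $\omega$. Nevertheless, the vector field bounds show that the boundary values of the resolvent vary continuously.

\begin{lemma}\label{lem:cont}
As an operator $H^{0,4}\to H^{1,-4}$, the resolvent $\mc R(\lambda)$ extends to a norm continuous function of $(\lambda,\omega)$ on each of the half-planes $\pm\Im\lambda\geq0$.
\end{lemma}

\begin{proof}
If $\mc V$ and $\Pi$ are replaced by zero, Eq.~\eqref{eq:LED} holds by Lemma \ref{lem:Kato}. Proposition \ref{prop:lin} and Cauchy--Schwarz on dyadic intervals then give
\[ \int_0^\infty(1+t)^\frac14\|e^{-itH}f\|_{1,-4}\,dt\lesssim\|f\|_\Sigma. \]
Hence $\mc R(\lambda)=i\int_0^\infty e^{it\lambda}e^{-itH}dt$ is H\"older continuous on $\Im\lambda>0$ as a map $\Sigma\to H^{1,-4}$, uniformly in $\omega$. By the identity $\mc R(\lambda)=\mc R(-1)+(\lambda+1)\mc R(\lambda)\mc R(-1)$, the same holds for bounded $\lambda$ with $H^{0,4}$ in place of $\Sigma$. Continuity in $\omega$ is clear for $\Im\lambda>0$, and it passes to the boundary by uniform convergence. For the lower half-plane we take complex conjugates.
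\end{proof}

\subsection{The linearized operator}

We use the following result of Jensen, Mourre, and Perry \cite{JMP}. If $|\partial^\alpha W|\leq C_\alpha\jx^{-1-|\alpha|}$ for all $\alpha$, and $\sigma>k+\frac12$, then $\tau\mapsto\jx^{-\sigma}\mc R(\tau+i0)\jx^{-\sigma}$ is of class $C^k$ on $(0,\infty)$.

\begin{proposition}\label{prop:LED}
The operator $\mc L$ has local energy decay, uniformly for $\omega$ near $\omega_0$.
\end{proposition}

\begin{proof}
Write $\mc H=\mc H_0+\sigma_3\mathbf V$, where $\mc H_0=\sigma_3(H+\omega)$ and $\mathbf V$ is the symmetric matrix operator that represents $\mc V$. For $\Im\lambda\geq0$, consider $\mc T(\lambda):=\sigma_3\mathbf V(\mc H_0-\lambda-i0)^{-1}$ on $H^{0,4}$. By Lemma \ref{lem:cont} it is norm continuous in $(\lambda,\omega)$. It is compact for $\Im\lambda>0$, and hence also on the real line. Splitting $V_1$ at $|x|=R\leq1$, we infer from Lemma \ref{lem:res} that $\|\mc T(\lambda)\|\lesssim R^{1/2}+R^{-1}|\lambda|^{-1/2}$ for large $|\lambda|$. Thus $\|\mc T(\lambda)\|\to0$ as $|\lambda|\to\infty$.

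We claim that $1+\mc T(\lambda)$ is injective for $\omega=\omega_0$ and $\lambda\neq0$. The argument is of Agmon's type \cite{Agm}. Let $g+\mc T(\lambda)g=0$ and $f:=(\mc H_0-\lambda-i0)^{-1}g$. Then $g=-\sigma_3\mathbf Vf$ belongs to $H^{0,\sigma}$ for all $\sigma$, and $\mc Hf=\lambda f$. By Hypothesis \ref{hyp:Q} it suffices to show $f\in L^2$.

This is clear unless $\lambda$ is real and $|\lambda|\geq\omega$. By symmetry, we may assume $\tau_0:=\lambda-\omega\geq0$. Then $f_2=-(H+\omega+\lambda)^{-1}g_2\in L^2$ and $f_1=\mc R(\tau_0+i0)g_1$. If $\tau_0=0$, then $\|f_1\|\leq\|H^{-1}g_1\|<\infty$ by Lemma \ref{lem:inv}. If $\tau_0>0$, we note that $\langle f,\sigma_3g\rangle=-\langle f,\mathbf Vf\rangle$ and $\langle f_2,g_2\rangle$ are real. So the spectral density $\mu(\tau):=\frac1\pi\Im\langle\mc R(\tau+i0)g_1,g_1\rangle$ vanishes at $\tau_0$. Since $\mu$ is nonnegative and $C^2$, it vanishes to second order. Consequently, $\|f_1\|^2\leq\int\mu(\tau)(\tau-\tau_0)^{-2}d\tau<\infty$, which proves the claim.

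By the Fredholm alternative and continuity,
\[ (\mc H-\lambda)^{-1}=(\mc H_0-\lambda)^{-1}(1+\mc T(\lambda))^{-1}:H^{0,4}\to H^{1,-4} \]
is uniformly bounded for $\Im\lambda>0$, $|\lambda|\geq\omega_0/2$, and $\omega$ near $\omega_0$. In the disc $|\lambda|\leq\omega_0/2$ the spectrum of $\mc H$ is discrete. Its total multiplicity there is two for $\omega=\omega_0$, and thus for nearby $\omega$. By Lemma \ref{lem:branch} it consists of $0$ alone. The associated Riesz projection $1-P$ acts on pairs $(v,\bar v)$ as
\[ v\mapsto\frac{\langle\Re v,Q\rangle Q'+i\langle\Im v,Q'\rangle Q}{\langle Q,Q'\rangle}. \]
By the maximum principle, $(\mc H-\lambda)^{-1}P:L^2\to H^2$ is uniformly bounded in the disc. So $(\mc H-\lambda)^{-1}P:H^{0,4}\to H^{1,-4}$ is bounded and holomorphic on the whole upper half-plane.

Now extend $F$ by zero beyond $T$ and take the Fourier--Laplace transform in $t$. The Paley--Wiener theorem gives $\|Pv\|_{L^2H^{1,-4}}\lesssim\|F\|_{L^2H^{0,4}}$. Since $(1-P)v$ is controlled by $\Pi v$, this proves Eq.~\eqref{eq:LED}.
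\end{proof}

\section{The nonlinear problem}

We now prove Theorems \ref{thm:stab} and \ref{thm:scat}.

\subsection{Modulation}

Since $\langle Q,Q'\rangle\neq0$, the implicit function theorem provides $C^1$ functions $\theta,\omega$ with
\[ u=e^{i\theta}(Q_\omega+\eta),\qquad \Pi_{\omega(t)}\eta(t)=0, \]
as long as $u$ stays $L^2$-close to the orbit of $Q_{\omega_0}$. Initially, $\|\eta(1)\|_\Sigma+|\omega(1)-\omega_0|\lesssim\eps$. We separate the value at the origin from the field of the radiation and set
\begin{gather*}
\nu:=\Phi[|\eta|^2](0),\qquad \Psi:=\Phi[|\eta|^2]-\nu,\\
\Xi:=2\Phi[Q\Re\eta],\qquad \gamma:=\dot\theta-\omega+\nu.
\end{gather*}
Then Eq.~\eqref{eq:main} becomes
\begin{equation}\label{eq:eta}
i\partial_t\eta=\mc L_\omega\eta+(\gamma+\Psi+\Xi)\eta+F,\qquad F:=(\gamma+\Psi)Q-i\dot\omega Q'.
\end{equation}
From $\langle y\rangle^2\lesssim\jx^2+|x-y|^2$ and Hardy's inequality we get $\int|x-y|^{-2}|\eta(y)|^2dy\lesssim\jx^2\|\eta\|_{1,-1}^2$. As $\Psi(0)=0$, it follows that
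\begin{equation}\label{eq:Psi}
|\Psi|+|\nabla\Psi|\lesssim\jx^3\|\eta\|_{1,-1}^2.
\end{equation}
We differentiate $\Pi_\omega\eta=0$ and use $L_-Q=0$ and $L_+Q'=-Q$. This gives
\begin{align*}
\dot\omega\langle Q-\Re\eta,Q'\rangle&=\langle(\gamma+\Psi+\Xi)\Im\eta,Q\rangle,\\
\gamma\langle Q+\Re\eta,Q'\rangle&=\dot\omega\langle\Im\eta,\partial_\omega Q'\rangle-\langle\Psi Q+(\Psi+\Xi)\Re\eta,Q'\rangle.
\end{align*}
If $\|\eta\|_{1,-1}$ is small, Eqs.~\eqref{eq:loc} and \eqref{eq:Psi} imply
\begin{equation}\label{eq:mod}
|\gamma|\lesssim\|\eta\|_{1,-1}^2,\qquad |\dot\omega|\lesssim\|\eta\|_{1,-4}^2+\|\eta\|_{1,-1}^4.
\end{equation}

We make the bootstrap assumption that the decomposition exists on $[1,T]$ and that
\begin{equation}\label{eq:boot}
\|\eta\|_{\mc X_T}+\sup_{[1,T]}|\omega-\omega_0|\leq\eps_1
\end{equation}
for a small $\eps_1$. Then $\|\eta\|_{1,-1}\lesssim\eps_1t^{-1+a}$ by Eq.~\eqref{eq:Hardy}. Eq.~\eqref{eq:mod} and dyadic summation yield
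\begin{equation}\label{eq:cons}
\begin{aligned}
|\gamma(t)|+\|F(t)\|_{1,6}+\int_t^T\big(|\dot\omega|+\|\eta\|_{1,-4}^2\big)ds&\lesssim\eps_1^2t^{-2+2a},\\
\int_t^T\|\eta\|_{1,-4}\,ds&\lesssim\eps_1t^{-\frac12+a}.
\end{aligned}
\end{equation}

\subsection{Sharp decay}

Define $w$ by $e^{i\theta}\eta(t,x)=t^{-3/2}e^{i|x|^2/(2t)}w(t,x/t)$. Then $\|\nabla w\|=\|J\eta\|$, so $\|w\|_{H^1}\lesssim\eps_1t^a$. Eq.~\eqref{eq:eta} takes the form
\begin{equation}\label{eq:w}
i\partial_tw=-\frac1{2t^2}\Delta w+Y(t,ty)w+G,\qquad Y:=V+\Phi[Q^2]+\Xi+\Phi[|\eta|^2],
\end{equation}
where $\|G\|=\|F+\Xi Q\|$. By Eq.~\eqref{eq:cons}, $\int_t^T\|G\|\,ds\lesssim\eps_1t^{-1/2+a}$.

The real potential $Y$ does not appear in the equation for $|w|^2$, which allows us to remove the loss $t^a$ from the modulus. The next lemma is a variant of the density argument in \cite{PauXie,Xie}.

\begin{lemma}\label{lem:modulus}
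Assume Eq.~\eqref{eq:boot}. For $1\leq s\leq t\leq T$ and $2\leq q<\frac6{1+4a}$,
\[ \big\||w(t)|-|w(s)|\big\|\lesssim\eps_1s^{-\frac12+a},\qquad \|w(t)\|_{L^q}\leq C_q\eps_1. \]
\end{lemma}

\begin{proof}
First let $t\leq2s$. Set $h:=s^{-1/2}$, $\psi:=\chi_h/\|\chi_h\|$, and $M(t,y):=\|\psi(\cdot-y)w(t)\|$. The triangle inequality gives
\[ \big|M(t,y)-|w(t,y)|\big|\leq\big\|\psi\,[w(t,y+\cdot)-w(t,y)]\big\|. \]
Hence $\big\|M-|w|\big\|\lesssim h\|\nabla w\|$. On the other hand, Eq.~\eqref{eq:w} implies
\[ |\partial_tM^2|\leq2M\big(t^{-2}\|\nabla\psi(\cdot-y)\cdot\nabla w\|+\|\psi(\cdot-y)G\|\big), \]
so that $\|\partial_tM\|\lesssim t^{-2}h^{-1}\|\nabla w\|+\|G\|$. Together these prove the first bound for $t\leq2s$. Interpolating with $\|w\|_{L^6}\lesssim\eps_1s^a$, we find
\[ \big\||w(t)|-|w(s)|\big\|_{L^q}\lesssim\eps_1s^{a-\frac{6-q}{4q}}. \]
The exponent is negative in the stated range, so both claims follow by dyadic summation.
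\end{proof}

Recall the standard inequalities
\begin{equation}\label{eq:HLS}
\begin{gathered}
\|\Phi[\rho]\|_{L^\infty}\lesssim\|\rho\|_{L^1}^\frac13\|\rho\|_{L^2}^\frac23,\\
\|\nabla\Phi[\rho]\|_{L^3}\lesssim\|\rho\|_{L^{3/2}},\qquad \|\Phi[\rho]\|_{L^6}\lesssim\|\rho\|_{L^{6/5}}.
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Assume Eq.~\eqref{eq:boot}. As in \cite{BusPer,Cuc}, we freeze the frequency at $\omega_*:=\omega(T)$. Eq.~\eqref{eq:eta} then reads $i\partial_t\eta=\mc L_{\omega_*}\eta+N+F$, where
\[ N:=(\mc L_\omega-\mc L_{\omega_*})\eta+(\gamma+\Psi+\Xi)\eta. \]
Lemma \ref{lem:modulus} gives $\|\eta\|_{L^q}\lesssim\eps_1t^{-3(1/2-1/q)}$ for $2\leq q\leq4$. Thus, by Eq.~\eqref{eq:HLS},
\[ \|\Psi\|_{L^\infty}+\|\nabla\Psi\|_{L^3}\lesssim\eps_1^2t^{-1}. \]
We estimate the multiplication operators in $N$ by Eq.~\eqref{eq:mult}, and the difference of the operators $B$ by Eqs.~\eqref{eq:loc} and \eqref{eq:Hardy}. This gives
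\[ \|N\|_{X_t}\lesssim\big(|\omega-\omega_*|+|\gamma|+\eps_1^2t^{-1}+\|\eta\|_{1,-4}\big)\|\eta\|_{X_t}. \]
By Eq.~\eqref{eq:cons}, we have $\int_1^t\|N\|_{X_s}ds\lesssim\eps_1^2t^a$ and $\|tF\|_{L^2H^{1,6}}\lesssim\eps_1^2$. Moreover, $|\Pi_{\omega_*}\eta|\lesssim|\omega-\omega_*|\|\eta\|_{1,-4}$, so $\|t\,\Pi_{\omega_*}\eta\|_{L^2}\lesssim\eps_1^2$. Propositions \ref{prop:lin} and \ref{prop:LED} and Eq.~\eqref{eq:cons} now yield
\[ \|\eta\|_{\mc X_T}+\sup_{[1,T]}|\omega-\omega_0|\leq C(\eps+\eps_1^2). \]
With $\eps_1=4C\eps$ and $\eps$ small, this improves Eq.~\eqref{eq:boot} by a factor $\frac12$. By Lemma \ref{lem:modulus} we have $\|\eta(T)\|\lesssim\eps_1$, so the decomposition extends beyond $T$. Hence Eq.~\eqref{eq:boot} holds for all $T$, and the theorem follows from Eq.~\eqref{eq:cons} and Lemma \ref{lem:modulus}.
\end{proof}

\subsection{Modified scattering}

It remains to identify the two phases.

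\begin{proof}[Proof of Theorem \ref{thm:scat}]
By Lemma \ref{lem:modulus} there is a function $\rho\geq0$ with
\[ \big\||w(t)|-\rho^\frac12\big\|\lesssim\eps t^{-\frac12+a},\qquad \|\rho^\frac12\|_{L^2\cap L^4}\lesssim\eps. \]
Eq.~\eqref{eq:HLS} and H\"older's inequality imply
\begin{equation}\label{eq:field}
\|\Phi[|w|^2-\rho]\|_{L^\infty}\lesssim\eps^2t^{-\frac17},\qquad \|\Phi[|w|^2-\rho]\,w\|\lesssim\eps^3t^{-\frac12+a}.
\end{equation}
Now $\dot\theta=\omega+\gamma-t^{-1}\Phi[|w|^2](0)$. By Eqs.~\eqref{eq:cons} and \eqref{eq:field},
\[ \theta(t)=\omega_+t-\Phi[\rho](0)\log t+\theta_++O(\eps^2t^{-\frac17}). \]

We turn to the radiation. Let $1\leq s\leq t\leq2s$ and $h:=s^{-1/6}$, and set
\[ \Lambda:=\frac{Z_+}{|y|}+\Phi[\rho],\qquad \Lambda_h:=\frac{Z_+}{\max\{|y|,h\}}+\Phi[\rho]. \]
We write Eq.~\eqref{eq:w} as $i\partial_tw=-\frac1{2t^2}\Delta w+t^{-1}\Lambda_hw+G_h$ and claim that
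\begin{equation}\label{eq:Gh}
\int_s^{2s}\|G_h\|\,dt\lesssim\eps s^{-\frac1{18}+a}.
\end{equation}
The contributions of $G$, $\Xi$, and $t^{-1}\Phi[|w|^2-\rho]$ are $O(\eps s^{-1/2+a})$ by Eqs.~\eqref{eq:cons} and \eqref{eq:field}. The remaining potential satisfies
\[ \Big|V+\Phi[Q_\omega^2]-\frac{Z_+}{\max\{|x|,ht\}}\Big|\lesssim\frac{1_{|x|\leq ht}}{|x|}+(ht)^{-2}+|\omega-\omega_+|. \]
The last two terms contribute $O(\eps s^{-2/3})$. For $1\leq R\leq|x|\leq ht$ we have $t/|x|\lesssim(R^{-1/2}+h)m$. Hence, for any $R\geq1$,
\[ \big\|1_{|x|\leq ht}|x|^{-1}\eta\big\|\lesssim R^4\|\eta\|_{1,-4}+t^{-1}(R^{-\frac12}+h)\|\eta\|_{X_t}. \]
Choosing $R=s^{1/9}$ and using Eq.~\eqref{eq:cons}, we arrive at Eq.~\eqref{eq:Gh}.

Since $\nabla\Phi[\rho]\in L^3$, multiplication by $e^{i\Lambda_h\log(t/s)}$ has norm $O(h^{-2})$ on $H^1$ and on $H^{-1}$. Let $d:=e^{i\Lambda_h\log(t/s)}w(t)-w(s)$. Integrating the equation, we obtain $d=d_1+d_2$, where $d_1$ comes from the Laplacian and
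\[ \|d\|_{H^1}\lesssim\eps h^{-2}s^a,\qquad \|d_1\|_{H^{-1}}\lesssim\eps h^{-2}s^{-1+a},\qquad \|d_2\|\lesssim\eps s^{-\frac1{18}+a}. \]
From $\|d\|^2\leq\|d_1\|_{H^{-1}}\|d\|_{H^1}+\|d_2\|\|d\|$ we conclude that $\|d\|\lesssim\eps s^{-1/18+a}$. Replacing $\Lambda_h$ by $\Lambda$ changes $d$ by at most $2\|w\|_{L^2(|y|\leq h)}\lesssim h\|\nabla w\|$. Therefore,
\[ \big\|e^{i\Lambda\log t}w(t)-e^{i\Lambda\log s}w(s)\big\|\lesssim\eps s^{-\frac1{18}+a}\leq\eps s^{-\frac1{20}}. \]
By dyadic summation, $e^{i\Lambda\log t}w(t)$ converges in $L^2$ at this rate. Its limit $w_+$ satisfies $|w_+|^2=\rho$, which completes the proof.
\end{proof}

\section{Small solutions}\label{sec:small}

From now on we assume Hypothesis \ref{hyp:S} instead of Hypothesis \ref{hyp:Q}. Let $P_c:=1-\langle\cdot,\varphi\rangle\varphi$. The distorted Fourier transform $\mc F$ of $H_V$ maps $P_cL^2$ unitarily onto $L^2$, annihilates $\varphi$, and turns $H_V$ into $\frac12|\xi|^2$.

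\subsection{The operator $E$}

By the results of Jensen and Kato \cite{JenKat}, the spectral density of $H_V$ at energy $\tau>0$ is bounded from $H^{0,3}$ to $H^{0,-3}$ with norm $O(\min\{\tau^{1/2},1\})$. The vanishing at $\tau=0$ is where the threshold condition enters. Plancherel's theorem in time, as in \cite{Kat}, gives
\begin{equation}\label{eq:JK}
\int_\R\|e^{-isH_V}P_cf\|_{0,-3}^2\,ds\lesssim\int\min\{|\xi|,1\}\,|\mc Ff(\xi)|^2d\xi.
\end{equation}
Let $R\geq1$. The trapping potential enters Eq.~\eqref{eq:Mor} through $U:=b_R\cdot\nabla V$, and $|U|\lesssim\jx^{-6}$ uniformly in $R$. We define the corresponding correction by
\[ \langle Ef,g\rangle:=-\int_0^\infty\big\langle Ue^{-isH_V}P_cf,e^{-isH_V}P_cg\big\rangle\,ds. \]

\begin{lemma}\label{lem:E}
The operator $E$ is self-adjoint and satisfies $i[H_V,E]=P_cUP_c$. Uniformly in $R$ we have
\[ \|Ef\|\lesssim\min\big\{\|f\|,\|f\|^\frac12\|\nabla f\|^\frac12\big\}. \]
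\end{lemma}

\begin{proof}
Hardy's inequality gives $\||\xi|\mc Ff\|^2=2\langle H_VP_cf,f\rangle\lesssim\|\nabla f\|^2$. So the right-hand side of Eq.~\eqref{eq:JK} is bounded by both $\|f\|^2$ and $C\|f\|\|\nabla f\|$. The estimates follow by Cauchy--Schwarz. Conjugating $E$ with $e^{itH_V}$ moves the lower limit of integration to $t$, and differentiation in $t$ yields the commutator.
\end{proof}

\subsection{A distorted Morawetz estimate}

The gain of half a derivative at small frequencies is what allows us to localize $E$.

\begin{proposition}\label{prop:Mor}
There exist $R\geq1$ and $\delta>0$ with the following property. Let $Y(t,x)$ be real, with $|Y|\leq\delta$ and $\nabla Y$ bounded. If $v\in C([1,T],H^1)$ solves $i\partial_tv=(H_V+Y)v+F$, then
\begin{align*}
\int_1^T\|v\|_{1,-2}^2\,dt\lesssim{}&\|v\|_{L^\infty H^1}^2+\int_1^T\big(\|F\|_{0,2}^2+|\langle v,\varphi\rangle|^2\big)dt\\
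&+\int_1^T\Big(\int b_R\cdot\nabla Y\,|v|^2dx\Big)_+dt.
\end{align*}
\end{proposition}

\begin{proof}
Set $g:=\chi_Rv$ and $\mc M:=\langle A_{b_R}v,v\rangle+\langle Eg,g\rangle$, so that $|\mc M|\leq C_R\|v\|_{H^1}^2$. By Eq.~\eqref{eq:Mor},
\[ \frac d{dt}\langle A_{b_R}v,v\rangle\geq\tfrac12\|v\|_{(R)}^2-\langle Uv,v\rangle-\int b_R\cdot\nabla Y\,|v|^2-C_R\|F\|_{0,2}\|v\|_{(R)}. \]
Next, $i\partial_tg=H_Vg+G$ with $G=\frac12[\Delta,\chi_R]v+\chi_R(Yv+F)$. Lemma \ref{lem:E} gives
\[ \frac d{dt}\langle Eg,g\rangle=\langle UP_cg,P_cg\rangle+2\Im\langle G,Eg\rangle. \]
In the following, implicit constants are independent of $R$. We have $\|g\|\lesssim R\|v\|_{(R)}$ and $\|\nabla g\|\lesssim\|v\|_{(R)}$. Therefore,
\[ \|Eg\|\lesssim R^\frac12\|v\|_{(R)},\qquad \|G\|\lesssim(R^{-1}+\delta R)\|v\|_{(R)}+\|F\|. \]
Moreover, $\|v-g\|_{0,-3}\lesssim R^{-2}\|v\|_{(R)}$, and $\|g\|_{0,-3}\lesssim\|v\|_{(R)}$ by Hardy's inequality. Since $v-P_cg=P_c(v-g)+\langle v,\varphi\rangle\varphi$, we obtain
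\[ |\langle UP_cg,P_cg\rangle-\langle Uv,v\rangle|\lesssim R^{-2}\|v\|_{(R)}^2+|\langle v,\varphi\rangle|\|v\|_{(R)}. \]
Adding up and using Young's inequality, we find
\begin{align*}
\dot{\mc M}\geq{}&\big(\tfrac14-CR^{-\frac12}-C\delta R^\frac32\big)\|v\|_{(R)}^2-\int b_R\cdot\nabla Y\,|v|^2\\
&-C_R\big(\|F\|_{0,2}^2+|\langle v,\varphi\rangle|^2\big).
\end{align*}
We choose first $R$ large and then $\delta$ small. Since $\|v\|_{1,-2}\leq C_R\|v\|_{(R)}$, integration in time finishes the proof.
\end{proof}

\subsection{Applications}\label{sec:smallproofs}

The map $(f_1,f_2,f_3)\mapsto\Phi[f_1\bar f_2]f_3$ is bounded on $e^{-\mu\jx}H^2$. So the usual Lyapunov--Schmidt construction, see \cite{PilWay} or \cite[Lemma 2.1]{GNT}, applies in this space for small $\mu>0$. For small $z\in\C$ it yields standing waves $Q[z]$, with frequency depending only on $|z|$, such that
\[ \langle Q[z],\varphi\rangle=z,\qquad Q[e^{i\alpha}z]=e^{i\alpha}Q[z]. \]
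Denoting the real derivative by $D$, we have, in every $H^{2,\sigma}$,
\[ Q[z]=z\varphi+O(|z|^3),\qquad DQ[z]\zeta=\zeta\varphi+O(|z|^2|\zeta|). \]
For $z>0$, the function $Q[z]$ is the lowest eigenfunction of $H_V+\Phi[Q[z]^2]$ and hence positive. The mass $\|Q[z]\|^2\geq|z|^2$ is strictly increasing in $|z|$. For $|x|\geq1$ we have
\[ x\cdot\nabla\Phi[|Q[z]|^2]=-\|Q[z]\|^2|x|^{-1}+O(|z|^2|x|^{-2}), \]
which is nonpositive outside a ball independent of $z$. Consequently,
\begin{equation}\label{eq:signQ}
b_R\cdot\nabla\Phi[|Q[z]|^2]\leq C|z|^2\jx^{-4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Let $Q=Q[z]$. Here $c_\infty=0$, so $Z=\|Q\|^2>0$. Suppose that $\mc Hf=\lambda f$ with $\lambda\neq0$. By Lemma \ref{lem:branch}, $\lambda$ is real. Then $v:=e^{-i\lambda t}f_1+e^{i\lambda t}\bar f_2$ is a periodic solution of $i\partial_tv=\mc Lv$ with time average zero. We have
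\[ \tfrac d{dt}\langle\Re v,Q\rangle=0,\qquad \tfrac d{dt}\langle\Im v,Q'\rangle=\langle\Re v,Q\rangle, \]
and therefore $\Pi v=0$. Differentiating the equation for $Q[z]$ along $z>0$ shows that $\partial_zQ$ is a multiple of $Q'=-L_+^{-1}Q$. Both $Q/z$ and $\partial_zQ$ equal $\varphi+O(z^2)$. Thus $|\langle v,\varphi\rangle|\lesssim z^2\|v\|_{1,-2}$.

The function $e^{i\omega t}v$ solves the equation of Proposition \ref{prop:Mor} with $Y=\Phi[Q^2]$ and $F=2e^{i\omega t}B\Re v$. We have $\|F\|_{0,2}\lesssim z^2\|v\|_{1,-2}$. In view of Eq.~\eqref{eq:signQ}, all integrals on the right-hand side can be absorbed if $z$ is small. Hence $\int_1^\infty\|v\|_{1,-2}^2\,dt<\infty$. By periodicity, $v=0$, and so $f=0$.
\end{proof}

\begin{remark}\label{rem:gap}
Under Hypothesis \ref{hyp:S}, no ground state, whatever its size, has an eigenvalue with $0<|\lambda|<\omega$. Indeed, $L_+\geq L_-\geq H_V+\omega$, so $L_\pm\geq\omega$ on $Q^\perp$ by the min-max principle. An eigenfunction gives $L_+f=\lambda g$ and $L_-g=\lambda f$ with $0\neq f\perp Q$. Let $g^\perp$ be the projection of $g$ onto $Q^\perp$. Then
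\[ \omega\max\{\|f\|^2,\|g^\perp\|^2\}\leq|\lambda||\langle f,g\rangle|\leq|\lambda|\|f\|\|g^\perp\|, \]
which forces $|\lambda|\geq\omega$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Conservation of mass and energy gives $\|u(t)\|_{H^1}\lesssim\eps$. Set $z:=\langle u,\varphi\rangle$, $Q:=Q[z]$, and $\eta:=u-Q$. Then $\langle\eta,\varphi\rangle=0$ and $|z|+\|\eta\|_{H^1}\lesssim\eps$. Let $\omega$ be the frequency of $Q$, define $\nu$ and $\Psi$ as before, and put $\Xi:=2\Phi[\Re(\bar Q\eta)]$. The total field
\[ Y:=\Phi[|u|^2]=\Phi[|Q|^2]+\Xi+\Phi[|\eta|^2] \]
satisfies $|Y|+|\nabla Y|\lesssim\eps^2$. Pairing Eq.~\eqref{eq:main} with $\varphi$ gives
\[ \zeta:=i\dot z+(\omega-\nu)z=\langle Y\eta+(\Psi+\Xi)Q,\varphi\rangle. \]
Since $DQ[z](iz)=iQ$, we obtain
\[ i\partial_t\eta=(H_V+Y)\eta+F,\qquad F:=(\Psi+\Xi)Q+iDQ[z](i\zeta). \]
We have $\|\eta\|_{1,-1}^2\lesssim\eps\|\eta\|_{1,-2}$ and $|\Xi|+\jx^2|\nabla\Xi|\lesssim\eps\|\eta\|_{1,-2}$. Together with Eq.~\eqref{eq:Psi}, these bounds imply
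\[ \|F\|_{0,2}\lesssim\eps^2\|\eta\|_{1,-2},\qquad \int|b_R\cdot\nabla\Xi||\eta|^2\lesssim\eps^2\|\eta\|_{1,-2}^2. \]
The field of $Q$ is handled by Eq.~\eqref{eq:signQ}. The self-interaction has a sign because $\nabla b_R\geq0$:
\begin{multline*}
\int b_R\cdot\nabla\Phi[|\eta|^2]\,|\eta|^2\\
=-\frac12\iint\frac{(b_R(x)-b_R(y))\cdot(x-y)}{|x-y|^3}|\eta(x)|^2|\eta(y)|^2\,dx\,dy\leq0.
\end{multline*}
For small $\eps$, Proposition \ref{prop:Mor} therefore yields $\int_1^\infty\|\eta\|_{1,-2}^2\,dt\lesssim\eps^2$.

The function $\|\eta\|_{0,-2}^2$ is integrable and has a bounded derivative, so it tends to zero. Furthermore, $\frac d{dt}\|\eta\|^2=2\Im\langle F,\eta\rangle$ is integrable. It follows that
\[ \|Q[z(t)]\|^2=\|u_1\|^2-\|\eta(t)\|^2-2\Re\langle Q[z(t)],\eta(t)\rangle \]
converges, and hence so does $|z(t)|$.
\end{proof}

\end{document}
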